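\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,a4wide}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\geom}{\,\dot\wedge\,}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\sep}{\medskip\begin{center}$\diamond$\end{center}\medskip}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Entropy and invariant measure without finite energy]{Dynamics of rational maps with small topological degree: entropy and invariant measure without finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
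\maketitle

\begin{abstract}
Diller, Dujardin and Guedj constructed a canonical mixing measure for 1-stable surface maps with small topological degree $\la_2<\la_1$, under a finite energy hypothesis. We replace that hypothesis by a necessary and sufficient one: the current $T^-$ must not be carried by curves. This always holds for birational maps, so every birational surface map with $\la_1>1$ has a mixing measure of maximal entropy.

We also prove that the topological entropy of every rational surface map with $\la_2<\la_1$ is $\log\la_1$. Finally, we exhibit a birational map of infinite energy, and a cubic map of $\PP^2$ with no measure of maximal entropy. The latter disproves a conjecture of Guedj.
\end{abstract}

\section*{Introduction}

Let $f:X\dashrightarrow X$ be a dominant rational self-map of a smooth complex projective surface, with indeterminacy set $I^+$, first dynamical degree $\la=\la_1$ and topological degree $\la_2$. We assume that $f$ has \emph{small topological degree}, $\la_2<\la_1$. The topological entropy, computed on the points whose orbits miss $I^+$, is at most $\log\la_1$ \cite{ds}. Guedj conjectured that this value is attained by a canonical mixing measure \cite[Conjecture 3.2]{g1}. Invariant measures are always assumed to give no mass to $I^+$.

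Suppose that $f$ is \emph{1-stable}, that is, $(f^n)^*=(f^*)^n$ on $H^{1,1}(X)$. Diller, Dujardin and Guedj \cite{ddg1} proved that for a K\"ahler form $\om$ the currents
$$T_n^+=\la^{-n}(f^n)^*\om,\qquad T_n^-=\la^{-n}(f^n)_*\om$$
converge to a laminar current $T^+$ and a woven current $T^-$. We scale $\om$ so that $\{T^+\}\cdot\{T^-\}=\{T^\pm\}\cdot\{\om\}=1$. Their main theorem on the intersection \cite[Theorem 2]{ddg2} assumes \emph{finite dynamical energy}, an integrability condition on the potentials of $T^\pm$. It says that $T^+\wedge T^-$ is then invariant and mixing, and is the geometric intersection of the two currents. Its entropy is $\log\la_1$ by \cite{ddg3}. They left open whether the energy is always finite.

Stronger energy conditions appear in the work of Bedford--Diller \cite{bd} and Dujardin \cite{du3} on birational maps, and of De Th\'elin--Vigny \cite{dv} in higher dimension. Jonsson and Reschke \cite{jr} verified the Bedford--Diller condition for birational maps over number fields. Diller and Roeder \cite{dr} treated a class of toric maps without 1-stability. Recently Luo and Zhou \cite{lz} proved uniqueness among measures of maximal entropy that integrate the logarithm of the distance to the singular set. For existence on surfaces they still rely on finite energy.

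\sep

Our first result removes the energy hypothesis. If $S^\pm$ are integrals of holomorphic disks, $S^+\geom S^-$ denotes the measure obtained by integrating the isolated intersection points of these disks.

\begin{theo}\label{theo:measure}
Let $f$ be a 1-stable rational self-map of a projective surface, with small topological degree. Assume that $T^-$ is not carried by a countable union of curves. Then $T^+\wedge T^-_n$ converges to a probability measure $\mu_f$ that gives no mass to curves. Moreover:
\begin{enumerate}[i.]
\item $\mu_f$ is invariant and mixing;
\item $\mu_f$ has entropy $\log\la_1$;
\item $\mu_f$ is the geometric intersection of $T^+$ and $T^-$. That is, for every $\e>0$ there are finitely many disjoint open sets $U_j$, and in each a uniformly laminar $S_j^+\le T^+$ and a uniformly woven $S_j^-\le T^-$, such that $\sum S_j^+\geom S_j^-$ is at most $\mu_f$ and has mass at least $1-\e$.
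\end{enumerate}
\end{theo}

The hypothesis follows from finite energy, by \cite[Proposition 1.11]{ddg2}. It is also necessary: if it fails, every measure $S^+\geom S^-$ is carried by curves. For a birational map it is automatic, because $T^-$ is the current $T^+$ of $f^{-1}$, which charges no curve \cite[Theorem 2.4]{ddg1}. Since birational maps have 1-stable models \cite{df}, we obtain the following.

\begin{coro}
Every birational self-map of a complex projective surface with $\la_1>1$ has a mixing invariant probability measure of entropy $\log\la_1$ that gives no mass to curves.
\end{coro}

For the topological entropy we need neither 1-stability nor any condition on currents.

\begin{theo}\label{theo:entropy}
Let $f$ be a dominant rational self-map of a projective surface with $\la_2<\la_1$. For every $\e>0$ there is a compact set $\Lambda\subset X\setminus I^+$ with $f(\Lambda)\subset\Lambda$ and $h_{\rm top}(f|_\Lambda)>\log\la_1-\e$. Hence $h_{\rm top}(f)=\log\la_1$.
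\end{theo}

Together with \cite{g2}, this gives $h_{\rm top}(f)=\log\max(\la_1,\la_2)$ whenever $\la_1\ne\la_2$. Our last result shows that Theorem \ref{theo:measure} covers maps of infinite energy, and that its hypothesis can fail.

\begin{theo}\label{theo:examples}
Put $a=2\cos\pi\theta$ and
$$g_\theta(x,y)=\Big(y,\ ay-x+\frac1y\Big),\qquad f_\theta(x,y)=\Big(y,\ ay-x+\frac1{x+y^2}\Big).$$
For $\theta$ in a dense $G_\delta$ subset of $(0,1)$, both maps are 1-stable on $\PP^2$ with small topological degree, and:
\begin{enumerate}
\item the birational map $g_\theta$ has infinite dynamical energy, and its current $T^+$ and measure $\mu_{g_\theta}$ are carried by a pluripolar set;
\item for $f_\theta$ we have $\la_1=3$, $\la_2=2$, and $T^-$ is the line at infinity. The topological entropy is $\log3$, but every invariant probability measure has entropy less than $\log3$.
\end{enumerate}
\end{theo}

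Thus the existence statement in Guedj's conjecture is true for birational surface maps and false in general. We do not address uniqueness or periodic points, nor the existence of a maximal measure for non-invertible maps without a 1-stable model.

\sep

The method is to discard the orbits that come very close to the indeterminacy and critical sets. Logarithmic cutoffs have small Dirichlet energy, so the surviving part of a closed current is almost closed. We show that it still grows at a rate close to $\la_1$. The recursion used for this comes from a big class, an idea that Matsuzawa--Wang \cite{mw} and Xie \cite{x} applied to heights and degrees. Theorem \ref{theo:entropy} then follows from Yomdin's theorem.

Along surviving orbits, $T^+$ and $T^-$ are too thinly spread to be everywhere nearly tangent. This produces one transverse intersection, from which ergodic arguments recover the whole measure. These arguments build on Bedford--Lyubich--Smillie \cite{bls} and on Dujardin's theory of laminar currents \cite{du1,du2,du3}. The examples exploit an irrational rotation on an invariant line, as Favre did in \cite{fa}. The family $g_\theta$ is the one studied in \cite[\S4.4]{ddg2}.

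In \S\ref{sec:weights} we collect estimates on currents and curves. In \S\ref{sec:survivors} we study the surviving orbits and prove Theorem \ref{theo:entropy}. Theorem \ref{theo:measure} is proved in \S\ref{sec:measure}, and Theorem \ref{theo:examples} in \S\ref{sec:examples}.

\section{Weighted currents}\label{sec:weights}

The map $f$ plays no role in this section. We write $|d\psi|^2=d\psi\wedge d^c\psi$, $\pair SB=\int S\wedge B$ and $\|S\|=\pair S\om$. The letters $c,C$ denote positive constants.

\subsection{The energy of a weight}

\begin{lem}\label{lem:energy}
Let $\Theta$ be a positive closed current of bidimension $(1,1)$ on a complex manifold, $\Omega\ge0$ a smooth $(1,1)$ form, and $\psi$ a compactly supported real $C^1$ function. Put $m=\int\psi^2\Omega\wedge\Theta$ and $E=E(\psi)=\int|d\psi|^2\wedge\Theta$.
\begin{enumerate}
\item If $v$ is smooth near the support of $\psi$, with oscillation at most $t$ and $dd^cv\ge-\Omega$, then
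$$\int\psi^2|dv|^2\wedge\Theta\le2tm+4t^2E,\qquad\Big|\int\psi^2dd^cv\wedge\Theta\Big|\le4\sqrt{tE(m+tE)}.$$
\item If $0\le\chi\le1$ is $C^2$ and $dd^c\chi\ge-\Omega/M$, then $E(\psi\chi)\le E(\psi)+m/M$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize $0\le v\le t$ and let $D=\int\psi^2|dv|^2\wedge\Theta$. Stokes' theorem and Cauchy--Schwarz give $D\le tm+2t\sqrt{ED}$ and $|\int\psi^2dd^cv\wedge\Theta|\le2\sqrt{ED}$, whence (1). For (2), use the identity $E(\psi\chi)=\int(\chi^2|d\psi|^2-\psi^2\chi\,dd^c\chi)\wedge\Theta$.
\end{proof}

A \emph{weighted current} is a current $S=h_*(\psi^2R)$, given with its presentation. Here $R$ is a positive closed $(1,1)$ current on an open set $U\subset X$, the map $h:U\to X$ is holomorphic, and $\psi\in C^1_c(U)$. We set
$$E(S)=\int|d\psi|^2\wedge R,\qquad N_t(S)=\|S\|+tE(S).$$

\subsection{A bilinear estimate}

\begin{pro}\label{pro:bilinear}
Let $S$ and $B=\phi^2R'$ be weighted currents, with $R'$ smooth. If the form $B$ has Lipschitz norm at most $e^t$, where $t\ge1$, then
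$$\pair SB\le C\,N_t(S)\big(N_t(B)+e^{-t}\big),$$
with $C$ depending only on $(X,\om)$.
\end{pro}

\begin{proof}
Embed $X$ in a projective space. Then $\sigma=x\wedge y$ is a section of a Hermitian bundle on $X\times X$ whose zero scheme is the diagonal. Put $\rho=e^{-2t}$, $v=\log(|\sigma|^2+\rho^2)$ and $\Omega=\om(x)+\om(y)$. The oscillation of $v$ is $O(t)$. For $C$ large, $\Omega_\rho=C\Omega+dd^cv$ is positive, and in local coordinates it dominates $c\rho^{-2}dd^c|x-y|^2$ on $\{|x-y|\le c\rho\}$.

Integrating $S\otimes B$ against $\rho^{-4}(dd^c|x-y|^2)^2$ over this set amounts to pairing $S$ with an average of translates of $B$. A partition of unity therefore gives
$$\pair SB\le C\int(S\otimes B)\wedge\Omega_\rho^2+C\rho e^t\|S\|.$$
Pull back by $h\times\mathrm{id}$ and apply Lemma \ref{lem:energy}(1) with $\Theta=\Omega_\rho\wedge(R\otimes R')$ and the weight $\psi\phi$. The last integral is at most
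$$C\int\big(\psi^2\phi^2\Omega+t\phi^2|d\psi|^2+t\psi^2|d\phi|^2\big)\wedge\Omega_\rho\wedge(R\otimes R').$$
In the terms containing $\om(x)$ or $|d\psi|^2$, only the part of $\Omega_\rho$ in the variable $y$ contributes. Lemma \ref{lem:energy}(1) in that variable bounds these terms by $CN_t(S)N_t(B)$. The other two terms are symmetric.
\end{proof}

\subsection{Flat disks}

Cover $X$ by finitely many balls, each relatively compact in a chart whose coordinates $(z_1,z_2)$ are rational functions. A \emph{flat disk} of radius $r$ centered at $x$ is a graph of slope at most $1/100$ over the disk of radius $r$ in its tangent line at $x$. We fix a small $r_0$ and only consider $r\le r_0$.

Let $\phi:\Sigma\to X$ be a non-constant holomorphic map from a compact Riemann surface with finitely many marked points. For $\phi(s)$ in a given ball, let $\varrho(s)$ be the supremum of the $r$ such that some neighborhood of $s$, free of marked points, is mapped biholomorphically onto a flat disk of radius $r$ centered at $\phi(s)$. The next lemma is a variant of Dujardin's estimate \cite{du1}.

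\begin{lem}\label{lem:size}
If the area of $\phi$, the genus and the number of marked points are at most $D$, then $\{\varrho<r\}$ has area at most $CDr^2$.
\end{lem}

\begin{proof}
By symmetry it suffices to consider the points $s$ where the slope $p=d(z_2\circ\phi)/d(z_1\circ\phi)$ has modulus at most $1$. The meromorphic function $p$ has degree $O(D)$. Mark also the poles and critical points of $z_1\circ\phi$, and the points where $p\in\{2,3,\infty\}$. By Riemann--Hurwitz, the local degrees of $z_1\circ\phi$ at all marked points add up to $O(D)$.

Suppose that the inverse branch of $z_1\circ\phi$ at $s$ extends to a disk of radius $Kr$ without meeting a marked point. If $K$ is a large constant, Schottky's theorem shows that $p$ varies by less than $10^{-3}$ on the disk of radius $2r$, so $\varrho(s)\ge r$. Otherwise $s$ is joined to a marked point by the lift of a segment of length at most $Kr$. The points so joined to a marked point of local degree $e$ have $z_1$-area at most $e\pi K^2r^2$.
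\end{proof}

\begin{lem}\label{lem:cross}
There is a constant $K_0$ with the following property. Let two flat disks of radius $r$ have centers at distance at most $\rho=e^{-t}$, where $t\ge1$. If the angle $\vartheta$ between their tangent lines at the centers satisfies $\sin\vartheta\ge K_0\rho t/r$, then the disks have an isolated intersection.
\end{lem}

\begin{proof}
Note that $r\ge K_0\rho$. If $\vartheta\ge1/2$, apply Rouch\'e's theorem. Otherwise both disks contain graphs over one disk of radius $r/2$. Their difference $h$ satisfies $|h|\le r$, $|h(0)|\le C\rho$ and $|h'(0)|\ge c\vartheta-C\rho/r$. If $h$ had no zero, Harnack's inequality for $\log(r/|h|)$ would give $|h'(0)|\le Cr^{-1}|h(0)|\log(r/|h(0)|)\le C\rho t/r$.
\end{proof}

\begin{lem}\label{lem:thin}
Let $R$ be a positive closed current on $X$ and let $\rho$ be small. Let $h:B(x,4\rho)\to X$ be a holomorphic embedding such that $Dh$ and its inverse are bounded by $\rho^{-1/2}$. Then $h^*R$ has mass at most $C\|R\|\rho^2\log(1/\rho)$ in $B(x,\rho)$.
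\end{lem}

\begin{proof}
Take $\|R\|=1$ and a local potential $\varphi\le0$ of bounded $L^1$ norm. Its supremum on any ball of radius $c\rho^{3/2}$ is at least $-C\log(1/\rho)$. So the negative psh function $\varphi\circ h$ is that large somewhere in $B(x,\rho)$. Its mean modulus on $B(x,2\rho)$ is then $O(\log(1/\rho))$, which gives the bound.
\end{proof}

\section{Orbits avoiding the singular set}\label{sec:survivors}

In this section $f$ need not be 1-stable. Put $\om_j=(f^j)^*\om$ and $\delta_j=\int\om\wedge\om_j$. Products involving the $\om_j$ are integrated over the Zariski open set where these forms are smooth.

\subsection{The cutoffs}

We assume that there is a number $b$ with
\begin{equation}\label{eq:b}
\beta:=b-2\ge4\la_2,\qquad\delta_2>2b\delta_1.
\end{equation}
This will be arranged by passing to an iterate. On a resolution of $f$ and $f^2$, the class of $\Xi=\om_2+\la_2\om-b\om_1$ satisfies $\Xi^2\ge2\la_2(\delta_2-2b\delta_1)>0$ and $\Xi\cdot\om>0$. It is therefore big, that is, the sum of a K\"ahler class and an effective real divisor. Hence there is a function $v\le0$, smooth apart from logarithmic poles along this divisor, with
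\begin{equation}\label{eq:big}
\om_2+\la_2\om+dd^cv\ge b\,\om_1.
\end{equation}

Fix a curve $Z$ outside which $f^2$ is holomorphic, $f$ is a local biholomorphism and $v$ is smooth. Fix a curve $Z'$ containing $Z$ and its total image under $f$. Let $u=-\log|s_Z|$ and $u'=-\log|s_{Z'}|$ for defining sections, normalized so that $0\le u\le u'$. By \L ojasiewicz inequalities,
\begin{equation}\label{eq:loj}
v\ge-C(1+u),\qquad u\le C(1+u'\circ f).
\end{equation}
Likewise, the derivatives of order at most $3$ of $f$ and of its local inverse at $x$ are $O(e^{Cu(x)})$.

Let $\kappa\in\{1,2\}$, let $M\ge1$, and put
$$M_j=\kappa^jM,\qquad\chi_j=\max(1-u/M_j,0)^4,\qquad\psi_k=\prod_{j<k}\chi_j\circ f^j.$$
By convexity, $dd^c\chi_j\ge-C\om/M_j$. Given a positive closed current $R$ on $X$, consider the weighted currents
$$S_k=f^k_*(\psi_k^2R),\qquad m_k=\|S_k\|,\qquad E_k=E(S_k).$$
Lemma \ref{lem:energy}(2) gives $E_{k+1}\le E_k+Cm_k/M_k$. Thus, under the condition
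\begin{equation}\tag{$H_n$}
m_{j+1}\ge\beta m_j\quad\text{for all }j<n,
\end{equation}
we have
\begin{equation}\label{eq:Ek}
E_j\le E_{j+1}':=Cm_j/M_j\quad\text{and}\quad E_{j+1}\le Cm_j/M_j\qquad\text{for all }j\le n,
\end{equation}
with $C$ independent of $M$ and $n$.

\subsection{Growth of the surviving mass}

\begin{defi}
A family of weighted currents $B_s=\phi_s^2R_s$, $s\ge1$, with $R_s$ smooth, is \emph{negligible} if:
\begin{enumerate}[(a)]
\item $\phi_s$ and $R_s$ have Lipschitz norms at most $e^{Cs}$;
\item $E(B_s)\le C/s$;
\item $\pair{B_s}{f^j_*\om}\to0$ as $s\to\infty$, for each $j\ge0$.
\end{enumerate}
\end{defi}

For example, fix $\eta>0$ and let $\phi_s$ be a fixed smooth function of $u'/s$, equal to $0$ for $u'\le\eta s/2$ and to $1$ for $u'\ge\eta s$. Then $\phi_s^2\om$ is negligible. Indeed (b) follows from Lemma \ref{lem:energy}(1) applied to a truncation of $-u'$, and (c) holds because $f^j_*\om$ has $L^1$ coefficients.

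\begin{lem}\label{lem:deep}
Let $(B_s)$ be negligible and $\e>0$. There are $l$ and $s_0$, independent of $M$, such that $\pair{S_n}{B_{M_n}}\le\e m_n$ whenever $n\ge l$, $M_n\ge s_0$ and $(H_n)$ holds.
\end{lem}

\begin{proof}
Put $s=M_n$. Then $\pair{S_n}{B_s}=\pair{S_{n-l}}B$, where
$$B=\Big(\phi_s\circ f^l\prod_{i<l}\chi_{n-l+i}\circ f^i\Big)^2(f^l)^*R_s.$$
The Lipschitz norm of $B$ is at most $e^t$ with $t=Cls$. Here and below, $C$ does not depend on $l$. By (c), $\|B\|\le\pair{B_s}{f^l_*\om}\to0$ as $s\to\infty$. Applying Lemma \ref{lem:energy}(2) $l$ times, on a resolution of $f,\dots,f^l$, gives
$$E(B)\le\la_2^lE(B_s)+\frac{C\kappa^l}s\sum_{i<l}\la_2^i\pair{B_s}{f^{l-i}_*\om}.$$
So $N_t(B)\le Cl\la_2^l$ once $s$ is large in terms of $l$. By \eqref{eq:Ek}, $N_t(S_{n-l})\le Cl\kappa^lm_{n-l}$. Proposition \ref{pro:bilinear} and $(H_n)$ now yield
$$\pair{S_n}{B_s}\le Cl^2(\kappa\la_2/\beta)^lm_n\le Cl^22^{-l}m_n.\qedhere$$
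\end{proof}

\begin{thm}\label{thm:growth}
Suppose that $R$ gives no mass to curves and that $\int R\wedge\om_{j+1}>\beta\int R\wedge\om_j$ for all $j\ge0$. If $M$ is large enough, then $(H_n)$ holds for every $n$.
\end{thm}

\begin{proof}
For fixed $j$, $m_j\to\int R\wedge\om_j$ as $M\to\infty$. So $(H_l)$ holds for any given $l$ when $M$ is large. Assume $(H_{k+1})$ with $k+1\ge l$, and let us prove $(H_{k+2})$.

Let $\eta>0$ be small and $t=\eta M_{k+1}$. Let $\tilde v=\tau(v)$ be a regularized maximum of $v$ and $-t$, with $\tau$ convex, $0\le\tau'\le1$, and $\tilde v=v$ on $\{v>1-t\}$. By \eqref{eq:big},
$$\om_2+\la_2\om+dd^c\tilde v\ge b\,\mathbf 1_{\{v>1-t\}}\,\om_1.$$
Pull this back by $f^k$ and integrate against $\psi_{k+2}^2R$. By Lemma \ref{lem:energy}(1) and \eqref{eq:Ek}, the term $dd^c\tilde v$ contributes at most $C\sqrt\eta\,(m_{k+1}+m_{k+2})$.

On the set $\{u'\circ f^{k+1}<c\eta M_{k+1}\}$ we have $v\circ f^k>1-t$ by \eqref{eq:loj}, and also $\chi_{k+1}^2\circ f^{k+1}\ge1-8\eta$. By Lemma \ref{lem:deep}, the complement of this set accounts for at most $\eta m_{k+1}$ of the mass $m_{k+1}$, if $l$ and $M$ are large in terms of $\eta$. Therefore
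$$m_{k+2}+\la_2m_k+C\sqrt\eta\,(m_{k+1}+m_{k+2})\ge b(1-9\eta)m_{k+1}.$$
Since $\la_2m_k\le m_{k+1}/4$, this gives $m_{k+2}\ge(b-2)m_{k+1}$ when $\eta$ is small.
\end{proof}

\subsection{Topological entropy}

\begin{proof}[Proof of Theorem \ref{theo:entropy}]
Fix $\la_2<\la_0<\la_1$. For $N$ large, the iterate $F=f^N$ satisfies \eqref{eq:b} with $b=\la_0^N$, and also $\delta_1>b\delta_0$. We apply the preceding results to $F$, enlarging $Z$ so that points outside it avoid $I^+$ during $N$ steps of $f$.

Since $\Xi$ is big, $\delta_{j+2}+\la_2(F)\delta_j\ge b\delta_{j+1}$ for all $j$. By induction, $\delta_{j+1}>\beta\delta_j$. So Theorem \ref{thm:growth} applies with $R=\om$ and $\kappa=1$. Put $K=\{u\le M\}$ and $K_k=\{x:F^j(x)\in K\text{ for }j<k\}$. We get
$$\int_{K_k}\om\wedge(F^k)^*\om\ge c\beta^k.$$
Locally, $\om$ is dominated by an average of coordinate disks. Hence one such disk $\Delta_k$ satisfies $\operatorname{area}(F^k|_{\Delta_k\cap K_k})\ge c\beta^k$.

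Embed $X$ in a sphere and extend $F$, from a neighborhood of $K$, to a $C^\infty$ self-map of the sphere. Yomdin's theorem \cite{y} gives, for each $\e>0$, constants $\delta$ and $C$ such that the area of $F^k$ on the intersection of a coordinate disk with any $(k,\delta)$-Bowen ball is at most $Ce^{\e k}$. So $K_k$ contains at least $c\beta^ke^{-\e k}$ points that are $(k,\delta)$-separated.

Misiurewicz's proof of the variational principle turns these points into an invariant measure of entropy at least $\log\beta-\e$, supported in $\Lambda_0=\bigcap_kK_k$. The compact set $\Lambda=\bigcup_{i<N}f^i(\Lambda_0)$ avoids $I^+$ and has entropy at least $N^{-1}\log(\la_0^N-2)$. This is as close to $\log\la_1$ as we wish. The upper bound is \cite{ds}.
\end{proof}

\section{The canonical invariant measure}\label{sec:measure}

From now on $f$ is 1-stable. We take for $\om$ a multiple of the Fubini--Study form, so that $\om=\int[L]\,dL$ is an average of hyperplane sections.

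\subsection{The invariant currents}

Write $T^+=\alpha+dd^cG^+$ with $\alpha$ smooth and $G^+\le0$, and similarly for $T^-$. We use the following facts from \cite[Theorems 2, 3 and 2.4]{ddg1} and the construction of $T^\pm$ given there.
\begin{itemize}
\item[-] $f^*T^+=\la T^+$ and $f_*T^-=\la T^-$. The normalized pullbacks (pushforwards) of any smooth closed $(1,1)$ form converge to a multiple of $T^+$ (of $T^-$).
\item[-] $\la^{-n}G^+\circ f^n\to0$ and $\la^{-n}f^n_*G^-\to0$ in $L^1$.
\item[-] $T^+$ gives no mass to curves, and is a strongly approximable laminar current.
\end{itemize}
They have a standard consequence.

\medskip\noindent$(\star)$ \emph{If for every $l$ we can write $S=\la^{-l}(f^l)^*S_l$ with $S_l$ closed and $0\le S_l\le T^+$, then $S$ is a multiple of $T^+$. The same holds for pushforwards and $T^-$.}\medskip

Indeed $S_l=\alpha_l+dd^cv_l$, with $\alpha_l$ in a bounded set of harmonic forms and $G^+-C\le v_l\le0$. Thus $\la^{-l}v_l\circ f^l\to0$.

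\begin{lem}\label{lem:dichotomy}
Either $T^-$ is carried by countably many curves, or it gives no mass to curves.
\end{lem}

\begin{proof}
Let $R$ be the part of $T^-$ that charges no curve in Siu's decomposition, and let $p\in I^+$. Write $f^n=F\circ\pi^{-1}$ on a resolution, and let $\hat R$ be the strict transform of $R$. Then $F_*\hat R=\la^nR$.

By 1-stability, the normalized graph of $f^n$ is finite over $p$. Let $e_i$ be its local degrees there, so $\sum e_i=\la_2^n$, and let $p_i$ be the corresponding preimages of $p$. Near the $i$th point of the graph, $\operatorname{dist}(\pi,p_i)^{e_i}\le C\operatorname{dist}(F,p)$. We may assume that the maximal ideals of $p$ and $p_i$ pull back, under $F$ and $\pi$ respectively, to divisors $D$ and $D_i$. Then $D\le\sum e_iD_i$. As $\hat R$ meets every curve non-negatively, the Lelong numbers satisfy
$$\la^n\nu(R,p)=\hat R\cdot D\le\sum e_i\,\hat R\cdot D_i=\sum e_i\,\nu(R,p_i)\le C\la_2^n.$$
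So $\nu(R,p)=0$ for all $p\in I^+$, and $f_*R$ charges no curve. Hence $f_*R=\la R$. By $(\star)$, $R$ is a multiple of $T^-$.
\end{proof}

\emph{For the rest of this section we assume that $T^-$ gives no mass to curves.}

A \emph{flow box} $\LL$ is a compact family of disjoint graphs $z_1=\gamma(z_2)$, $|\gamma|\le1/10$, in a coordinate unit bidisk $Q$, which is the support of a nonzero uniformly laminar current dominated by $T^+$. The graphs are its \emph{plaques}. A \emph{horizontal graph} is a graph $z_2=\sigma(z_1)$ in $Q$ with $|\sigma|\le1/10$. It meets each plaque once, transversally.

Laminarity means that $T^+$ is carried by countably many flow boxes. We also use Dujardin's structure theorem \cite[Theorem 1.1]{du2} (see \cite{du3} and \cite[\S1]{ddg3} for surfaces other than $\PP^2$):
\begin{itemize}
\item[-] the restriction of $T^+$ to a flow box has the form $\int[\gamma]\,d\m(\gamma)$;
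\item[-] plaques of two flow boxes never have an isolated intersection.
\end{itemize}
The \emph{transverse measure} $\m$ has no atoms. Where $f^n$ is locally invertible, it maps small flow boxes to flow boxes and multiplies $\m$ by $\la^n$. Moreover
$$\int\operatorname{area}(f^n|_\gamma)\,d\m(\gamma)\le\int T^+\wedge\om_n=(\la_2/\la)^n.$$
A holomorphic disk of small area $A$ has diameter $O(\sqrt A)$ on compact subsets. Therefore:
\begin{equation}\label{eq:contract}
\text{$f^n$ contracts compact subsets of almost every plaque exponentially.}
\end{equation}

\subsection{A transverse intersection}

Given a flow box, consider the components of $(f^a|_L)^{-1}(Q)$ that $f^a$ maps biholomorphically onto horizontal graphs. Count these graphs, average over $L$ and divide by $\la^a$. This defines a measure $\n_a$, of bounded mass, on the compact space of horizontal graphs. It satisfies $\int[\Delta]\,d\n_a(\Delta)\le T^-_a$.

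\begin{pro}\label{pro:transverse}
There is a flow box for which $\limsup_N\frac1N\sum_{a\le N}\|\n_a\|>0$.
\end{pro}

\begin{proof}
We may replace $f$ by an iterate. Since $\la^{-j}\delta_j\to1$, we can then assume that $\la>2^{13}\la_2$ and that \eqref{eq:b} holds with $b=\la/3$, so that $\beta\ge\la/4$. We can also assume that
$$\la^{-1}f^*\om=\alpha_1+dd^cv_1,\qquad\alpha_1\le\alpha+\om/100,$$
where $\alpha_1$ is smooth and $v_1\le0$ is quasi-psh, smooth off $I^+$, with $v_1\ge-C(1+u)$.

Take $R=T^-$ and $\kappa=2$. We have $\int T^-\wedge\om_j=\la^j$, so Theorem \ref{thm:growth} applies, and we fix $M$ accordingly. Let $k$ be large, $n=2k$ and $s=M_n=4^kM$.

\smallskip\noindent\emph{Step 1: $\pair{S_n}\alpha\ge m_n/5$.}
Let $\tilde v_1$ be a regularized maximum of $v_1$ and $-\eta s$. The form $\alpha_1+dd^c\tilde v_1$ equals $\la^{-1}\om_1$ on $\{v_1>1-\eta s\}$, and is at least $-C\om$ everywhere. Pair it with $S_n$. By \eqref{eq:loj} and Lemma \ref{lem:deep}, the set $\{v_1\le1-\eta s\}$ accounts for a fraction $o(1)$ of both $m_n$ and $m_{n+1}$. Lemma \ref{lem:energy}(1) then gives
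$$\pair{S_n}{\alpha_1}+C\sqrt\eta\,m_n\ge(1-o(1))\la^{-1}m_{n+1}-o(m_n)\ge(1/4-o(1))m_n.$$
Taking $\eta$ small proves the claim.

\smallskip\noindent\emph{Step 2: smoothing at time $k$.}
Let $0\le\xi\le1$ be a function with $C^3$ norm at most $e^s$, to be chosen below, and put
$$w=\xi\circ f^k\prod_{j<k}\chi_{k+j}\circ f^j.$$
We have $\sum_{j\le n}M_j\le2s$. So within distance $e^{-C_0s}$ of the supports of $\psi_k$ and $w$, the map $f^k$, its local inverses and these two weights have $C^3$ norm at most $e^{C_0s}$. Put $t=C_1s$ and $\rho=e^{-t}$, with $C_1$ much larger than $C_0$.

Write $1=\sum\zeta_i^2$ with $\zeta_i$ supported in our coordinate balls. Convolve each $\zeta_i^2S_k$, in its chart, with a standard kernel $\varkappa_\rho\le C\rho^{-4}$ supported in $B(0,\rho)$. Call the sum $S_k^\rho$. The form
$$S'=f^k_*(w^2S_k^\rho)$$
has $C^2$ norm at most $e^{Ks}$, with $K$ independent of $k$ and $\xi$. We claim that for a suitable $\xi$,
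\begin{equation}\label{eq:pairing}
\pair{S'}{T^+}\ge m_n/10.
\end{equation}

Let $\eta>0$ be small and choose $q$ with $q\eta\ge2K+1$. The multiplier ideal sheaf of $qG^+$ is coherent. By the theorems of Skoda and Siu, its zero set $Y$ is finite and consists of points where $T^+$ has positive Lelong number (see \cite{dem}). By the Nullstellensatz, $\operatorname{dist}(\cdot,Y)^Ae^{-qG^+}$ is integrable for some $A$.

Put $\eta'=1/(2A+7)$. Near $p\in Y$, let $\ell=-\log|z-p|$, and let $\xi$ be a fixed function of $\ell/s$ equal to $1$ for $\ell\le\eta's$ and to $0$ for $\ell\ge2\eta's$. Elsewhere let $\xi=1$. With $G_\eta=\max(G^+,-\eta s)$ we get
\begin{equation}\label{eq:skoda}
\int_{\operatorname{supp}\xi}(G_\eta-G^+)\,\om^2\le Ce^{2A\eta's-q\eta s}\le Ce^{-2Ks}.
\end{equation}

The cutoff $\xi$ costs little. To see this, let $\phi_s$ be a cutoff near $p$ equal to $0$ for $\ell\le\eta's/2$ and to $1$ for $\ell\ge\eta's$. Let $R_s=\om+dd^c\tau(-\ell)$, where $\tau$ is convex, $0\le\tau'\le1$, $\tau$ is constant for $\ell\ge3\eta's$, and $\tau''\ge c/s$ for $\eta's\le\ell\le2\eta's$. Then
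$$(1-\xi^2)\om+s|d\xi|^2\le C\phi_s^2R_s\quad\text{near }p.$$
The family $\phi_s^2R_s$ is negligible. Conditions (a) and (b) are direct computations. For (c), observe that $f^j$ contracts no curve to $p$, since otherwise $(f^j)^*T^+=\la^jT^+$ would charge that curve. So $f^j_*\om$ has bounded potentials near $p$, hence zero Lelong number, and (c) follows from the Lelong--Jensen formula. By Lemma \ref{lem:deep}, for $k$ large,
$$\|(1-\xi^2)S_n\|=o(m_n),\qquad E(\xi^2S_n)\le Cm_n/s,$$
with $C$ independent of $\eta$.

Now $S'$ is an average, over translations by $z\in B(0,\rho)$, of sums of weighted currents indexed by $i$. For $z=0$ the sum is $\xi^2S_n$, and the energies add up to $E(\xi^2S_n)+O(m_k)$. Here $m_k\le\beta^{-k}m_n=o(m_n/s)$. Translating changes the energies and the pairings with $\om$ and $\alpha$ by at most $\rho e^{Cs}\le1/s$, where $C$ depends on $C_0$ but not on $C_1$. So Lemma \ref{lem:energy}(1), applied to smooth quasi-psh approximants of $G_\eta$, gives $|\pair{S'}{dd^cG_\eta}|\le C\sqrt\eta\,m_n$. Finally,
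$$\pair{S'}{T^+}=\pair{S'}\alpha+\pair{S'}{dd^cG_\eta}+\int(G^+-G_\eta)\,dd^cS'.$$
The last term tends to $0$ by \eqref{eq:skoda}. With Step 1, this proves \eqref{eq:pairing} for $\eta$ small.

Since $m_n\ge(\la/4)^{2k}$, we deduce
\begin{equation}\label{eq:lower}
\pair{\la^{-k}S_k^\rho}{w^2T^+}=\la^{-2k}\pair{S'}{T^+}\ge c\,16^{-k}.
\end{equation}

\smallskip\noindent\emph{Step 3: nearly tangent pairs contribute less.}
Fix a chart that accounts for a definite fraction of \eqref{eq:lower}. The inequality persists when $T^-$ and $T^+$ are replaced by $T^-_{a-k}$ and $T^+_{a'}$, with $a,a'$ large. These are averages of curves. On one side we have the maps $f^a|_L$, which have fixed genus and area $O(\la^a)$. On the other we have the normalizations $D_{a'}$ of the curves $f^{-a'}(L)$.

For generic $L$, the covering $D_{j+1}\to D_j$ has degree $\la_2$ and is ramified only over the $O(\la^j)$ points lying above $Z'$. Hence $D_{a'}$ has genus $O(\la^{a'})$, and it has $O(\la^{a'})$ points above the indeterminacy set of $f^{a'}$. We mark these points.

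Let $\sigma^-$ and $\sigma^+$ be the normalized and averaged area measures of these curves, with the weights inherited from \eqref{eq:lower}. Then
\begin{equation}\label{eq:angle}
\iint\varkappa_\rho(x-x')\sin^2\vartheta\;d\sigma^-d\sigma^+\ge c\,16^{-k},
\end{equation}
where $\vartheta$ is the angle between the tangent lines. Lemma \ref{lem:size} gives $\sigma^\pm(\varrho<r)\le Cr^2$, and therefore
$$\int\min(1,\rho t/\varrho)^2\,d\sigma^\pm\le C\rho^2t^3.$$
Apply Lemma \ref{lem:thin} to $f^k$ near the support of $w$, and to the at most $\la_2^k$ inverse branches of $f^k$ that meet the support of $\psi_k$. This gives, for every $x$,
$$\sigma^\pm(B(x,\rho))\le C\rho^2t\,(\la_2/\la)^k.$$
Consequently the pairs with $\sin\vartheta<2K_0\rho t/\min(\varrho,\varrho')$ contribute to \eqref{eq:angle} at most
$$Ct^4(\la_2/\la)^k\le C(256\la_2/\la)^k\le C\,32^{-k}.$$
Fix $k$ so large that this is less than half the right side of \eqref{eq:angle}. The remaining pairs have $\sigma^-\otimes\sigma^+$ measure bounded below, uniformly in $a$ and $a'$. Each of them consists of the centers of two flat disks satisfying the hypotheses of Lemma \ref{lem:cross}, with radius $r$ in a fixed finite set of dyadic numbers.

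\smallskip\noindent\emph{Step 4: passing to the limit.}
Regard $\sigma^\pm$ as measures on the compact spaces of flat disks of these radii. Take a subsequential limit in $a'$, and a subsequential limit of Ces\`aro means in $a$. The hypotheses of Lemma \ref{lem:cross} are closed conditions. So the supports of the two limits contain disks $\gamma_0$ and $\Delta_0$ with an isolated intersection.

For generic $L$ and $L'$, flat disks of $f^{-a'}(L)$ and $f^{-a'}(L')$ avoid the marked points, so they meet only at the $O(\la_2^{a'})$ preimages of $L\cap L'$. Pairs of such disks with an isolated intersection thus have measure tending to $0$. This is an open condition, so no two disks in the support of the limit of $\sigma^+$ have an isolated intersection.

Since $T^+$ charges no curve, this support contains disks $\gamma_1$ disjoint from $\gamma_0$ and arbitrarily close to it. Such a disk meets $\Delta_0$ transversally \cite[Lemma 6.4]{bls}. Choose a small bidisk at the intersection point, with axes along $\gamma_1$ and $\Delta_0$. The disks near $\gamma_1$ form a flow box, and those near $\Delta_0$ contain horizontal graphs. Each graph accounts for a bounded area of centers, so the Ces\`aro means of $\|\n_a\|$ do not tend to $0$.
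\end{proof}

We denote this flow box by $\LL_1$, and fix a subsequence along which the Ces\`aro means of $\n_a$ converge to a measure $\n\ne0$.

\subsection{Mixing}

Put $\mu_n=f^n_*(T^+\wedge\om)$. This probability measure gives no mass to curves, and equals $T^+\wedge T^-_n$ where $T_n^-$ is smooth.

\begin{lem}\label{lem:weak}
Let $g$ be a smooth function on $X$, or the product of $\mathbf 1_\LL$ with a smooth function compactly supported in the bidisk of a flow box $\LL$. Then $g\circ f^n-\int g\,d\mu_n\to0$ weakly in $L^\infty(T^+\wedge\om)$.
\end{lem}

\begin{proof}
We argue as in \cite{ddg1}. We may assume that $gT^+=\psi S$, with $0\le\psi\le1$ smooth and $S\le T^+$ closed near the support of $\psi$. Then $(g\circ f^n)T^+=\la^{-n}(f^n)^*(\psi S)$. By Cauchy--Schwarz on a resolution of $f^n$, the boundary of this current has mass $O((\la_2/\la)^{n/2})$. So all cluster values are closed and dominated by $T^+$. Each is the normalized pullback by $f^l$ of another one, for any $l$. By $(\star)$ they are multiples of $T^+$, and pairing with $\om$ identifies the constants.
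\end{proof}

Call a finite positive measure \emph{admissible} if it gives no mass to curves, is carried by countably many flow boxes, and vanishes on every $\m$-null union of plaques of a flow box. This class is stable under absolute continuity, finite-mass countable sums, and $f_*$.

Let $\sigma$ be an admissible probability measure and $g$ a smooth function. By \eqref{eq:contract}, $g\circ f^n$ is asymptotically constant on compact parts of almost every plaque. So $\int g\circ f^n\,d\sigma$ differs by $o(1)$ from the integral of $g\circ f^n$ against a fixed probability measure that is absolutely continuous with respect to $T^+\wedge\om$. Lemma \ref{lem:weak} gives
\begin{equation}\label{eq:mix}
\int g\circ f^n\,d\sigma-\int g\,d\mu_n\longrightarrow0.
\end{equation}

\begin{thm}
The measures $\mu_n$ converge to an admissible measure $\mu_f$, which is invariant and mixing.
\end{thm}

\begin{proof}
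Let $\mu'$ be a limit of Ces\`aro means of $\mu_n$ along our subsequence, and let $\mu''$ be its largest admissible minorant. Intersecting plaques with horizontal graphs, we see that $\mu_a\ge\m\otimes\n_a$ on $\LL_1$. Hence $\mu'\ge\m\otimes\n$. The last measure gives no mass to curves, since $\m$ has no atoms and $\int[\Delta]\,d\n\le T^-$ charges no curve. So it is admissible, and $\mu''\ne0$.

As $f$ is continuous off $I^+$, we have $f_*\mu''\le\mu'$. By maximality $f_*\mu''\le\mu''$, and the masses are equal, so $\mu''$ is invariant. Let $\mu_f$ be its normalization. Applying \eqref{eq:mix} to $\sigma=\mu_f$ shows that $\mu_n\to\mu_f$. Applying it to measures with a smooth density with respect to $\mu_f$ shows that $\mu_f$ is mixing.
\end{proof}

By \eqref{eq:mix}, $\mu_f$ is the only admissible invariant probability measure. When the energy is finite, it therefore coincides with the measure of \cite{ddg2}.

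\subsection{Entropy}

\begin{thm}
The measure $\mu_f$ has entropy $\log\la$.
\end{thm}

\begin{proof}
The upper bound follows from \cite{ds,g1}. For the lower bound we use a partition subordinate to the plaques, in the manner of \cite{bls,du3}. We discard the null set of points at which some iterate fails to be a local biholomorphism.

Let $Y=\LL_1\cap\{|z_2|<r\}$, with $r\in(1/2,1)$ chosen so that $\mu_f(\LL_1\cap\{||z_2|-r|<\e\})=O(\e)$. Almost every $r$ has this property, and $\mu_f(Y)>0$. Let $\mathcal P$ be the partition of $X$ into the plaques of $Y$ and the set $X\setminus Y$. Put $\mathcal Q=\bigvee_{n\ge0}f^{-n}\mathcal P$.

For almost every $x\in Y$, the atom $\mathcal Q(x)$ contains a neighborhood of $x$ in its plaque. Indeed, let $D$ be a small disk around $x$ in this plaque. By \eqref{eq:contract}, $f^n(D)$ is exponentially small. If it meets $Y$, it lies in a plaque of $\LL_1$, since plaques have no isolated intersections. By Borel--Cantelli, for large $n$ it then avoids $\{|z_2|=r\}$. So $f^n(D)$ lies in one atom of $\mathcal P$ for all large $n$. Shrinking $D$ takes care of the other $n$.

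Thus each plaque contains countably many atoms. Counting atoms and integrating with respect to $\m$ defines a $\sigma$-finite measure $\bar\m$ on $Y/\mathcal Q$. By admissibility, the normalized image $\bar\mu$ of $\mu_f|_Y$ has a density $h$ with respect to $\bar\m$.

The first return map to $Y$, with return time $\tau$, induces a countable-to-one map $\bar F$ of $Y/\mathcal Q$. Its Jacobian with respect to $\bar\m$ is $\la^\tau$. So its Jacobian with respect to $\bar\mu$ is $J=\la^\tau\,h\circ\bar F/h$, and $J\ge1$ by invariance. The coboundary $\log h\circ\bar F-\log h$ is bounded below by the integrable function $-\tau\log\la$, so it has integral zero. Rokhlin's inequality gives
$$h_{\bar\mu}(\bar F)\ge\int\log J\,d\bar\mu=\log\la\int\tau\,d\bar\mu.$$
The formulas of Kac and Abramov conclude the proof.
\end{proof}

\subsection{Geometric intersection}

Let $\mathbb P$ be the probability measure $([L]\wedge T^+)\,dL$ on pairs $(L,x)$ with $x\in L$. The law of $f^n(x)$ is $\mu_n$. For almost every $L$, the slice $[L]\wedge T^+$ is given by the transverse measures at transverse intersections with plaques.

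Fix $n$ and a compact set on which $f^n$ is a local biholomorphism. The pairs (plaque, horizontal graph) of $\LL_1$ that meet in this set form a compact family. So there are finitely many flow boxes such that, for each such pair, $f^n$ sends the intersection point into one of them and a piece of the graph onto one of its horizontal graphs. Varying $n$ and the compact set, we collect these in a countable family $\LL_1,\LL_2,\dots$

\begin{lem}\label{lem:special}
For every $\e>0$ there are $N$ and $C$ such that, for all large $n$, one can find a horizontal graph $\Delta$ of $\LL_1$ and at most $C\la^n$ domains $W\subset\Delta$ with the following properties.
\begin{itemize}
\item[-] $f^n$ maps $W$ biholomorphically onto the part $|z_1|<1/2$ of a horizontal graph of some $\LL_{i(W)}$, with $i(W)\le N$. Domains with the same index are disjoint.
\item[-] For all plaques $\gamma$ of $\LL_1$ outside a set of measure $\e$, the point $\gamma\cap\Delta$ lies in some $W$ and is mapped into $\LL_{i(W)}$.
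\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal G^N_a$ be the event that, for some $i\le N$, we have $f^a(x)\in\LL_i$ and $x$ lies in a component counted by the measure $\n_a$ of $\LL_i$. On $\mathcal G_a^1$, the law of the pair (plaque, graph) is $\m\otimes\n_a$. Refine our subsequence so that the Ces\`aro means of $\mathbb P(\mathcal G_a^N)$ converge to some $c_N$ for every $N$. Given $\e'>0$, choose $N$ with $\sup_{N'}c_{N'}-c_N<\e'$.

Fix $n$. Since $\mu_a\to\mu_f$, which charges no curve, there is $N'\ge N$ such that $\mathbb P(\mathcal G^1_a\setminus\mathcal G^{N'}_{a+n})<\e'$ for large $a$. Hence the Ces\`aro means of $\mathbb P(\mathcal G^1_a\setminus\mathcal G^N_{a+n})$ are eventually less than $2\e'$.

Each $L$ has $O(N\la^{a+n})$ components at time $a+n$, and each of them has slice measure $O(\la^{-a-n})$ over its flow box. Given a small $\e_0$, only $O(N\la^a/\e_0)$ of them have area more than $\e_0$ at time $a$. These account for probability $O(N\la^{-n}/\e_0)$, which is less than $\e'$ for large $n$. For the others, the part over $|z_1|<1/2$ has small diameter at time $a$. On $\mathcal G^1_a$, it therefore lies in the component that gives the horizontal graph of $\LL_1$.

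Since $\n\neq0$, Markov's inequality now selects a graph $\Delta$ with $O(N\la^n)$ domains and an exceptional set of plaques of measure $O(\e')$.
\end{proof}

We now pass from these special graphs to generic curves. Say that a point $x$ on a curve is \emph{$(N,\delta)$-good at time $n$} if two conditions hold. First, $f^n(x)\in\LL_i\cap\{|z_2|\le1/2\}$ for some $i\le N$. Second, $f^n$ maps a neighborhood of $x$ in the curve biholomorphically onto a flat disk of radius $\delta$, centered at $f^n(x)$, which makes an angle at least $\delta$ with the plaque.

\begin{lem}\label{lem:transfer}
Let $\tau$ be a small disk transverse to $\LL_1$ with $\operatorname{area}(f^n|_\tau)=O(\la^n)$, and let $\tau'\Subset\tau$. For every $\e>0$ there are $N$ and $\delta$ such that, for large $n$, the points of $\tau'\cap\LL_1$ that are not $(N,\delta)$-good at time $n$ have transverse measure at most $3\e$.
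\end{lem}

\begin{proof}
Take $N$, $\Delta$ and the domains $W$ from Lemma \ref{lem:special}. Deforming one transversal holomorphically into another defines a holomorphic motion of the points of intersection with the plaques. By S\l odkowski's theorem \cite{sl}, the holonomy from $\Delta$ to $\tau$ thus extends to a quasiconformal homeomorphism $h$ of the plane. As $\Delta$ varies, these maps stay in a compact family.

Let $g_W$ be the inverse of $z_1\circ f^n|_W$, restricted to the disk $D$ of radius $1/4$. Let $E_W$ be the set of plaques through $\tau'$ associated with $W$ in Lemma \ref{lem:special}. Its measure is $O(\la^{-n})$. We make three reductions, discarding total measure at most $\e$.
\begin{itemize}
\item[-] By Koebe's theorem and disjointness, all but boundedly many of the sets $g_W(D)$ are small. So we may assume that $h(g_W(D))\subset\tau$.
\item[-] The sets $h(g_W(D))$ overlap at most $N$ times. So we may assume that $f^n$ has area at most a constant $A$ on each of them.
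\item[-] By \eqref{eq:contract}, we may assume that for $\gamma\in E_W$ the points $f^n(\gamma\cap\tau)$ and $f^n(\gamma\cap\Delta)$ lie on one plaque of $\LL_{i(W)}$, at a distance tending uniformly to $0$.
\end{itemize}
There are $O(\la^n)$ domains. So it suffices to show that, for every $\e'>0$, there is $\delta$ such that for large $n$ the plaques of each $E_W$ giving bad points have measure at most $\e'\la^{-n}$.

Suppose not, and take a sequence of counterexamples with $n\to\infty$ and $\delta\to0$. After affine normalizations of $\tau$, and extraction, the maps $h\circ g_W$ converge to a quasiconformal embedding $H$ of $D$. The correspondingly rescaled maps $f^n|_\tau$ have area at most $A$. So they converge, off a finite set, to a holomorphic map $\Phi$ on $H(D)$. The graphs $f^n(W)$ converge to a graph $z_2=\sigma(z_1)$ in a fixed box $\LL_i$.

In the coordinate $z_1$, the measures $\la^n\m$ on the bad plaques converge to a nonzero measure $\varsigma$. It is dominated by the transverse measure of $\LL_i$, so it has no atoms. On its support, off a finite set, $\Phi(H(z))=(z,\sigma(z))$. Hence $\Phi$ is non-constant, and near these points it takes values in the graph of $\sigma$.

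Choose $z$ in the support at which the convergence is locally uniform and $\Phi'(H(z))\neq0$. Near $H(z)$ the approximating maps are then embeddings close to $\Phi$. So the nearby bad points are in fact good for a fixed $\delta$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theo:measure}]
Only (iii) remains. Apply Lemma \ref{lem:weak} to $g=\psi\mathbf 1_{\LL_1}$, where $0\le\psi\le1$ and $\psi=1$ on $\{|z_1|,|z_2|\le1/10\}$. We have $\int g\,d\mu_a\ge c\|\n_a\|$, which does not tend to $0$. So the set of points whose orbit never enters $\LL_1$ is null for $T^+\wedge\om$.

Thus, for almost every $L$, the slice $[L]\wedge T^+$ is carried by countably many disks in $L$, each mapped by some iterate onto a transversal of $\LL_1$. These transversals have area growth $O(\la^n)$. Lemma \ref{lem:transfer} and dominated convergence give, for each $\e>0$, numbers $N$ and $\delta$ with
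$$\limsup_{n\to\infty}\mathbb P\big(x\text{ is not $(N,\delta)$-good at time }n\big)<\e.$$

Divide $X$ into finitely many open cells $U_j$, with $\mu_f$-null boundaries, that are small compared with $\delta$ and with the bidisks of $\LL_1,\dots,\LL_N$. Let $S_j^+$ be the restriction of $T^+$ to the union of those boxes whose bidisk contains $\overline{U_j}$. It is uniformly laminar in $U_j$. Let $S^-_{j,n}\le T_n^-$ be formed by the pieces in $U_j$ of the flat disks at good points, each piece being counted once. Along a subsequence these weighted families of disks converge, and define uniformly woven currents $S_j^-\le T^-$.

We have $S_j^+\geom S^-_{j,n}\le\mu_n$, and isolated intersections persist under perturbation. So $S_j^+\geom S_j^-\le\mu_f$. Conversely, intersections at angle at least $\delta$ survive in the limit, and no mass is lost on the boundaries of the cells. Hence $\sum S_j^+\geom S_j^-$ has mass at least $1-\e$.
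\end{proof}

\section{Examples}\label{sec:examples}

We prove Theorem \ref{theo:examples}. In homogeneous coordinates, with $Q=xt+y^2$,
$$g_\theta=[y^2:ay^2-xy+t^2:yt],\qquad f_\theta=[yQ:(ay-x)Q+t^3:tQ].$$
Each map has the single indeterminacy point $[1:0:0]$. Each contracts a single curve, $\{y=0\}$ or $\{Q=0\}$, to $[0:1:0]$. Both act on the line at infinity $L_\infty$ by $[x:y]\mapsto[y:ay-x]$. The orbit of $[0:1:0]$ consists of the points $[\sin n\pi\theta:\sin(n+1)\pi\theta:0]$.

So for irrational $\theta$ the maps are 1-stable, with $\la_1=2$ and $\la_1=3$ respectively. For rational $\theta$ they are not 1-stable, and $\la_1$ is strictly smaller, by submultiplicativity of degrees.

\subsection{A birational map of infinite energy}

Let $F_\theta$ be the above homogeneous lift of $g_\theta$, divided by a constant so that $\|F_\theta\|\le\|\cdot\|^2$ for all $\theta$. The functions $G_{k,\theta}=2^{-k}\log\|F_\theta^k\|-\log\|\cdot\|$ decrease to an $\om$-psh function $G_\theta\le0$. For irrational $\theta$ it is the potential of $T^+_\theta$. At the fixed point $[1:e^{i\pi\theta}:0]$ it is bounded below independently of $\theta$. So the $G_\theta$ are bounded in $L^1$.

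Let $\theta_0$ be rational and $\e>0$. For large $k$, the components of $F^k_{\theta_0}$ have a common factor $P$ of degree at least $(1-\e)2^k$. Any cluster value $v$ of $G_\theta$ as $\theta\to\theta_0$ satisfies $v\le G_{k,\theta_0}$. Hence $\om+dd^cv\ge2^{-k}[P=0]$.

Choose a neighborhood $V$ of $\{P=0\}$ on which $G_{k,\theta}<-1/\e$ for all $\theta$ near $\theta_0$. For $\theta$ close enough to $\theta_0$, the current $\om+dd^cG_\theta$ has mass more than $1-2\e$ in $V$, and therefore in $\{G_\theta<-1/\e\}$.

By Baire's theorem, for generic $\theta$ the current $T^+$ is carried by the pluripolar set $\{G^+=-\infty\}$. By \cite[Proposition 2.2]{ddg2}, the dynamical energy is then infinite. Almost every plaque lies in this set, so the admissible measure $\mu_{g_\theta}$ is carried by it too. This proves (1).

\subsection{A map with no measure of maximal entropy}

Write $f=f_\theta$. The preimages of $(X,Y)\in\C^2$ are the points $(x,X)$ with
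$$(x+Y-aX)(x+X^2)=1.$$
This equation is monic of degree $2$ in $x$. So $\la_2=2$, and $f_*v=\sum v(\text{preimages})$ preserves the class of continuous psh functions on $\C^2$. Let $\ell=\log\|(x,y,1)\|\ge0$. The sum and product of the roots have degrees $2$ and $3$, which gives $f_*\ell\le3\ell+C$, uniformly in $\theta$.

It follows that the functions $3^{-n}f^n_*\ell+C(2/3)^n$ decrease to a psh function $\varphi_\theta\ge0$. It satisfies $f_*\varphi_\theta=3\varphi_\theta$ and is upper semicontinuous in $(\theta,x,y)$. For irrational $\theta$ it is a potential of $T^-$ on $\C^2$.

For rational $\theta$ we have $\deg f^n=o(3^n)$, so $\varphi_\theta$ is pluriharmonic. Being non-negative, it is a constant $c$, and $2c=3c$ forces $c=0$. The sets $\{\theta:\sup_{\ell\le j}\varphi_\theta<1/j\}$ are thus open and dense. Hence $\varphi_\theta\equiv0$ for generic $\theta$, and then $T^-=[L_\infty]$. Fix such an irrational $\theta$. By Theorem \ref{theo:entropy}, $h_{\rm top}(f)=\log3$. It remains to prove the following.

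\begin{pro}
Every invariant probability measure $\nu$ of $f$ has entropy less than $\log3$.
\end{pro}

\begin{proof}
By ergodic decomposition we may assume that $\nu$ is ergodic. On $L_\infty$ the map is a rotation, so we may also assume that $\nu(\C^2)=1$. Choose $R$ with $\nu(\ell\le R)>1/2$.

Let $\mathcal C_c$ be the set of continuous psh functions with $0\le v\le c(\ell+1)$. For such a function, $\int dd^cv\wedge\om\le c$. There is $A\ge1$ with $f^n_*\mathcal C_c\subset\mathcal C_{A3^nc}$ for all $n$. Fix $\delta<1/(12A)$. By Dini's theorem, we can fix $n$ so that $f^n_*(\ell+1)\le\delta3^n$ on $\{\ell\le R+1\}$, and also $2^n\le3\delta3^n$. Put $F=f^n$.

For $v\in\mathcal C_c$, define
$$\tilde v=\max\big(F_*v,\ 3\delta3^nc\,(\ell-R-\tfrac12)\big)\quad\text{on }\{\ell\le R+1\},$$
and extend it by the second function outside. Then $\tilde v\in\mathcal C_{3\delta3^nc}$, and $\tilde v=F_*v$ on $K=\{\ell<R+\frac12\}$.

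For $J\subset\{1,\dots,N\}$ with $|J|\ge N/2$, let $U_J$ be the set of points such that $F^j(x)\in K$ for all $j\in J$. Put $c_j=3\delta3^n$ for $j\in J$, and $c_j=A3^n$ otherwise. Given $0\le i\le i'\le N$, start with $v=\ell$ at time $i$ and push forward up to time $i'$, replacing $F_*v$ by $\tilde v$ at the times in $J$. This gives
$$\int_{U_J}(F^i)^*\om\wedge(F^{i'})^*\om\le2^{ni}\prod_{i<j\le i'}c_j\le\prod_{j=1}^Nc_j\le3^{nN}(3A\delta)^{N/2}.$$
Summing over $i$, $i'$ and $J$, we find that the graph of $(F,\dots,F^N)$ over $\bigcup U_J$ has volume at most $(N+1)^2\big(3^n\sqrt{12A\delta}\big)^N$.

We finish with Gromov's argument \cite{gr}. By Lelong's inequality, an $\e/2$-ball centered on this graph contains volume at least $c(\e)$, independently of $N$. So for small $\e$, the number of $(N,\e)$-separated $F$-orbits that spend at least half of their time in $\{\ell\le R\}$ grows at exponential rate at most $\log(3^n\sqrt{12A\delta})$.

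Some $F$-ergodic component of $\nu$ gives mass more than $1/2$ to $\{\ell\le R\}$, and it has entropy $nh_\nu(f)$. Apply Birkhoff's theorem and Katok's entropy formula \cite{k} to this component, on the closure of the space of orbits with its shift map. We obtain
$$nh_\nu(f)\le\log\big(3^n\sqrt{12A\delta}\big)<n\log3.\qedhere$$
\end{proof}

\end{document}
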